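\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{ThmMain}{Theorem~\ref{thm:main}}

\newcommand{\rk}{\mathit{rank}}
\newcommand{\sig}{\mathit{signal}}
\newcommand{\Hist}{{\cal H}}
\newcommand{\Buf}{{\cal B}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Depth First Search in Undirected Graphs\\ in a Single Pass and Subquadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spanning tree of an undirected graph on $n$ vertices can be found in one pass over its edges
with $O(n)$ words of memory. For a depth first search (DFS) tree, the known streaming algorithms
save space only by making many passes~\cite{KhanM19,ChangFHT20}. In a single pass, nothing
substantially better than storing the whole graph was known.

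We show that a DFS tree of any undirected graph can be computed with high probability in
{\em one pass} and $n^{3/2+o(1)}$ space, for any order of the edges. The algorithm runs in
polynomial time, and the root may be named after the pass. We obtain this as the case $k=0$ of
the first of the following results.

\begin{enumerate}
\item {\em Single Pass Fault Tolerant DFS}:\\
One pass and $n^{1+o(1)}(\sqrt n+k)$ space suffice to report a DFS tree after any $k$ deletions of
vertices or edges and any number of insertions. For $\sqrt n\le k\le n/2$ this space is optimal up
to the $n^{o(1)}$ factor.\item {\em Sparse Subgraphs for DFS}:\\
Every undirected graph has a subgraph with $n^{3/2+o(1)}$ edges that contains a DFS tree of the
graph for every root. The subgraph keeps this property under any $\sqrt n$ deletions and any number
of insertions.
\end{enumerate}

In contrast, one pass requires $n^{2-o(1)}$ bits if the graph is directed or if the stream may
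delete edges without limit. Our algorithm drops edges before it knows the tree. It then steers
the traversal so that every dropped edge becomes a back edge.
\end{abstract}

\section{Introduction}
Depth first search underlies many of the classical linear time graph algorithms, beginning with
those of Tarjan~\cite{Tarjan72} for biconnected and strongly connected components.
It is also a standard example of a computation that is hard to carry out without random access
to the graph, since each step depends on all the steps before it.

Let $G=(V,E)$ be a simple undirected graph with $n$ vertices and $m$ edges, and let $T$ be a rooted
spanning tree of a component of $G$. An edge of that component is a {\em back edge} if it joins a
vertex to one of its ancestors in $T$. The tree $T$ is a {\em DFS tree} exactly when all the edges of
the component are back edges. We study the problem of computing any DFS tree with a given root.

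In the {\em streaming} model the vertex set is known and the edges arrive one at a time, in an
arbitrary order that is fixed in advance. An algorithm is judged by the number of passes it makes
over this sequence and by its space, which we count in words of $O(\log n)$ bits.
The model with $\tilde O(n)$ space\footnote{$\tilde O(\cdot)$ suppresses factors polylogarithmic
in $n$. All logarithms are to base 2.} is called {\em semi-streaming}~\cite{FeigenbaumKMSZ05}.
In the {\em fault tolerant} setting, the stored information must also suffice to report a
solution after a bounded number of vertices and edges are deleted.

A single pass is the basic case, and it is the only option when the input cannot be replayed.
It poses a particular difficulty for DFS. One forgotten edge between two branches makes the
output wrong, and one late edge can force most of the tree to be rebuilt. So an algorithm that
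drops an edge has to make it a back edge of a tree that it cannot yet predict, and has to do so
without remembering the edge. We show that this is possible for all but $n^{3/2+o(1)}$ of the edges.

\subsection{Existing results}
A DFS tree can be found in one pass with $O(m)$ space, or in $O(n)$ passes with $O(n)$ space.
Farach-Colton et al.~\cite{FarachColtonHLT15} regarded computing it in few passes as hard.
Khan~\cite{Khan17} showed that a given DFS tree can be repaired after one update in $O(\log^2 n)$
passes and $O(n)$ space. He noted that building one in $o(n)$ passes was open even in relaxed
streaming models.

Khan and Mehta~\cite{KhanM19} answered that question with an algorithm that takes
$\lceil n/t\rceil$ passes and $O(nt)$ space, for any $t$. Chang, Farach-Colton, Hsu and
Tsai~\cite{ChangFHT20} reduced the number of passes in the semi-streaming model to
$\tilde O(\sqrt n)$, again with a trade-off between passes and space. They also pointed out that
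no nontrivial lower bound on the number of passes is known. Neither trade-off gives
$O(n^{2-\epsilon})$ space in a single pass for any constant $\epsilon>0$.
Baswana, Goel and Khan~\cite{BaswanaGK18} gave a single pass algorithm with $O(n\log n)$ space,
but only for random graphs.

Fault tolerant DFS was introduced by Baswana, Chaudhury, Choudhary and Khan~\cite{BaswanaCCK16}.
Their data structure was later simplified~\cite{BaswanaGT19} and adapted to the parallel
setting~\cite{Khan17}. These structures are designed for fast queries, and each of them stores
all $m$ edges.

\subsection{Our Results}
A {\em $k$-update} $U$ deletes at most $k$ vertices and edges in total, and then inserts any number
of vertices and edges. We write $G+U$ for the resulting graph. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $0\le k\le n$ there is a randomized polynomial time algorithm that makes one pass over
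the edges of an undirected graph $G$, uses
\[
n\,(\sqrt n+k)\cdot 2^{O(\sqrt{\log n\log\log n})}
\]
space, and produces a summary with the following guarantee. With probability at least $1-1/n$,
simultaneously for all $k$-updates $U$ and all vertices $r$ of $G+U$, a DFS tree of the component
of $r$ in $G+U$, rooted at $r$, can be computed in polynomial time from the summary, $U$ and $r$.
\end{theorem}

It has two main consequences.

\begin{enumerate}
\item {\em Single Pass DFS}:\\
A DFS tree of an undirected graph can be computed in one pass and $n^{3/2+o(1)}$ space.
To our knowledge this is the first single pass algorithm with truly subquadratic space for
general graphs.

\item {\em Single Pass Fault Tolerant DFS}:\\
For $\sqrt n\le k\le n/2$, the space needed to report a DFS tree after $k$ deletions is
$kn^{1+o(1)}$. The matching lower bound is in Section~\ref{sec:lower}.
\end{enumerate}

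For $k=0$ we do not reach semi-streaming space, and we do not claim that the exponent $3/2$ is
optimal. Section~\ref{sec:lower} explains why no such result is possible for directed graphs or for
streams with unlimited deletions.

\subsection{Applications of Single Pass DFS}
The summary is a subgraph together with $O(n)$ additional words. This gives the following results,
proved in Section~\ref{sec:apps}.

\begin{enumerate}
\item {\em Sparse Subgraphs for DFS}:\\
Every undirected graph $G$ has a subgraph $H$ with $n^{1+o(1)}(\sqrt n+k)$ edges such that,
for every $k$-update $U$ and every root, $H+U$ contains a DFS tree of $G+U$.

\item {\em Incremental DFS in Subquadratic Space}:\\
A DFS tree can be reported after each of any fixed sequence of edge insertions, in polynomial time
and $n^{3/2+o(1)}$ space, without any further access to past edges.
\end{enumerate}

\subsection{Overview}
Let $H$ be the stored subgraph and let $(a,b)$ be a dropped edge. Suppose that when a DFS of $H$
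first visits one of $a$ and $b$, the two are still joined by a path of unvisited vertices.
Then $(a,b)$ is a back edge of the resulting tree. It is therefore natural to drop an edge only if
$H$ has many short paths between its endpoints. This alone is not enough, because the traversal may
visit $\Omega(n)$ vertices before it meets $a$ or $b$, and so cut all these paths.

We address this in two steps. First, during the pass we collect at most about $\sqrt n$ disjoint
paths, called {\em lanes}, such that every dropped edge has an endpoint on a lane. A traversal that
reaches a lane can visit half of it at once. So the lanes can be exhausted by entering them only
$\tilde O(\sqrt n)$ times. Second, each lane receives a random {\em rank}, with higher ranks being
rarer. For a dropped edge with an endpoint of rank $i$, we ensure that many of the short paths
run through vertices of rank greater than $i$.

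The traversal then follows one rule. Whenever it comes near an unvisited lane vertex, it moves to
one of the lowest rank and halves what remains of that lane. If it touches a short path that
protects an edge, then it is near a lane of lower rank, and so the touch can be charged to an
attempt at such a halving. Hence only $n^{1/2+o(1)}$ vertices ever do harm, and it suffices for
the short paths to survive the loss of that many vertices.

It remains to store such paths in little space. The obstacle is that a vertex on a path may join
a lane, and get its rank, long after the edge is dropped. We give each vertex a weight
proportional to the current probability that its rank will be high. An edge is dropped if a random
set of vertices drawn with these weights is likely to contain a short path between its endpoints.
The same weights yield both the bound on the space and the guarantee on the dropped edges.

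Two ingredients come from earlier work. Path halving is due to Aggarwal and
Anderson~\cite{AggarwalA88} and is central to dynamic DFS~\cite{BaswanaCCK16,Khan17}.
Testing an edge against random vertex sets, and counting the kept edges through a random subgraph
of large girth, are techniques from fault tolerant spanners~\cite{DinitzK11,BodwinP19}.
Our test is closest to that of Bodwin, Dinitz and Robelle~\cite{BodwinDR21}.
What we add are the ranked lanes, the weights that anticipate future ranks, and the traversal
that turns such a subgraph into an exact DFS tree.

\section{Preliminaries}\label{sec:prelim}
We assume that $n$ exceeds a sufficiently large constant. The following parameters are fixed
throughout the paper.

\begin{itemize}
\item $\lambda=\lceil\log n\rceil$.
\item $s=\lceil\sqrt n\,\rceil$: the number of vertices on a lane.
\item $\ell=2\lambda$: a path is {\em short} if it has at most $\ell$ edges.
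\item $p=2^{-\kappa}$, where $\kappa=\lceil\sqrt{\lambda\log\lambda}\,\rceil$: the ratio between
the frequencies of consecutive ranks.
\item $L=\lceil 5\lambda/\kappa\rceil$: the largest permitted rank of a lane.
\item $q=s+k+1$ and $f=q\,(4\lambda^2)^{L+2}$: the short paths must survive the loss of $f$ vertices.
\item $\tau=40\lambda$: the number of trials in a test. Note that $e^{-\tau/8}\le n^{-7}$.
\item $F$: the least power of two that is at least $9f\tau/p$.
\end{itemize}

Both $\kappa$ and $L\log\lambda$ are $O(\sqrt{\lambda\log\lambda})$. Therefore
\begin{equation}\label{eq:F}
(L+1)F=(\sqrt n+k)\cdot 2^{O(\sqrt{\log n\log\log n})}.
\end{equation}

We use two standard facts.

\begin{lemma}[White Path Theorem~\cite{CormenLRS09}]\label{lem:white}
Suppose that when a DFS first visits a vertex $a$, there is a path from $a$ to $b$ all of whose other
vertices are unvisited. Then $b$ is a descendant of $a$ in the DFS tree.
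\end{lemma}

\begin{lemma}\label{lem:girth}
A graph on $N\le n$ vertices with no cycle of length at most $\ell$ has at most $2N$ edges.
\end{lemma}
\begin{proof}
Otherwise, repeatedly deleting vertices of degree at most two leaves a nonempty subgraph of minimum
degree at least three. As it has no cycle of length at most $2\lambda$, a ball of radius $\lambda$ in
this subgraph has at least $1+3(2^\lambda-1)>n$ vertices, which is impossible.
\end{proof}

The summary built by our algorithm is the following object.

\begin{definition}[Certificate]\label{def:cert}
A {\em certificate} for $G$ consists of a spanning subgraph $H$ of $G$ and at most $s$ vertex disjoint
paths of $H$, called {\em lanes}. Each lane has $s$ vertices and a rank in $\{0,\dots,L\}$.
A vertex on a lane has the rank of its lane, and all other vertices have rank $\infty$.
For every edge $(a,b)$ of $G$ that is not in $H$, there must be an $i\le L$ such that
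\begin{enumerate}
\item[{\rm P1:}] at least one of $a$ and $b$ has rank $i$, and
\item[{\rm P2:}] for every set $X$ of at most $f$ vertices, $H$ has a short path from $a$ to $b$
whose internal vertices have rank greater than $i$ and lie outside $X$.
\end{enumerate}
\end{definition}

Section~\ref{sec:traverse} computes a DFS tree from a certificate.
Section~\ref{sec:build} builds a small certificate in one pass.

\section{Traversing a Certificate}\label{sec:traverse}
Fix a certificate for $G$, a $k$-update $U$ and a root $r$. Let $H+U$ be the result of applying $U$
to $H$, where deleting an edge that is absent from $H$ has no effect. Inserted vertices have
rank $\infty$. We describe a deterministic DFS of $H+U$ whose tree is also a DFS tree of $G+U$.

At any moment, remove from the lanes the vertices and edges deleted by $U$ and the vertices visited
so far. The paths that remain are called {\em pieces}. Each deletion adds at most one piece, and so
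does the visit to $r$. Hence there are at most $q$ pieces just after $r$ is visited.

Let $z$ be the current vertex of the DFS. An unvisited vertex $y$ is {\em near} $z$ if $H+U$ has a
short path from $z$ to $y$ in which all vertices other than $z$ are unvisited.
We define $\sig(z)$ to be the smallest rank of a vertex near $z$, or $\infty$ if no vertex is near $z$.

\subsection*{Algorithm}
We visit $r$. Then, until the DFS backtracks from $r$, we repeat the following with the current
vertex $z$.

\begin{enumerate}
\item \textbf{Ordinary step, if $\sig(z)=\infty$:}\\
If $z$ has an unvisited neighbor, we move to any such neighbor. Otherwise we backtrack from $z$.

\item \textbf{Traversal of index $j$, if $\sig(z)=j<\infty$:}\\
We find a shortest path from $z$ through unvisited vertices to an unvisited vertex $y$ of rank $j$,
and call it the {\em approach}. We walk along the approach to $y$, and then along the piece of $y$
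to the end of that piece that is farther from $y$. After visiting each vertex $z'$ of this route, we
compute $\sig(z')$. If $\sig(z')<j$, the traversal stops at $z'$.
\end{enumerate}

The approach is short, and by the choice of $j$ and $y$ its internal vertices have rank greater
than $j$. So it meets the piece of $y$ only at $y$, and the route is a path of unvisited vertices.
The algorithm therefore always moves to an unvisited neighbor of the current vertex, and it
backtracks only when there is none. Thus it is a DFS of $H+U$.
An ordinary step visits no vertex of finite rank. A traversal of index $j$ visits no vertex of rank
less than $j$.

A traversal is {\em complete} if it reaches the end of its route, and {\em interrupted} otherwise.
An interrupted traversal is immediately followed by a traversal of smaller index.

\subsection*{Analysis}
Let $t_j$ be the number of traversals of index at most $j$, with $t_{-1}=0$.

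\begin{lemma}\label{lem:count}
For $0\le j\le L$ we have $t_j\le q\,(4\lambda^2)^{j+1}$.
\end{lemma}
\begin{proof}
Give a piece with $x$ vertices the potential $1+\lfloor\log x\rfloor$. This lies between $1$ and
$\lambda$, as $x\le s\le n/2$. Let $\Phi_j$ be the total potential of the pieces of rank $j$.
Just after $r$ is visited we have $\Phi_j\le\lambda q$. Removing a subpath from a piece increases
$\Phi_j$ by at most $\lambda$. Only the following events change $\Phi_j$.

\begin{enumerate}
\item A complete traversal of index $j$ replaces a piece with $x$ vertices by at most one piece, which
has at most $(x-1)/2$ vertices. This decreases $\Phi_j$ by at least $1$.

\item An interrupted traversal of index $j$ removes at most one subpath from one piece of rank $j$.
This increases $\Phi_j$ by at most $\lambda$. There are at most $t_{j-1}$ such traversals, since each
is immediately followed by a traversal of smaller index.

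\item A traversal of index less than $j$ visits vertices of rank $j$ only as internal vertices of its
approach. This increases $\Phi_j$ by at most $(\ell-1)\lambda$.
\end{enumerate}

Since $\Phi_j\ge0$, there are at most $\lambda q+\ell\lambda\,t_{j-1}$ complete traversals of index $j$.
Adding the interrupted ones and those of smaller index, we get
\[
t_j\le\lambda q+(2\lambda^2+2)\,t_{j-1}.
\]
The bound follows by induction, because $\lambda+2\lambda^2+2\le4\lambda^2$.
\end{proof}

Call a vertex {\em spent} if it is the first vertex or an internal vertex of the approach of some
traversal. At most $\ell\,t_L$ vertices are spent in the whole execution.

\begin{lemma}\label{lem:spent}
Let $i\le L$ and let $z$ be a vertex of rank greater than $i$. If $\sig(z)\le i$ immediately after
$z$ is first visited, then $z$ is spent.
\end{lemma}
\begin{proof}
Suppose that $z$ is visited by a traversal of index $j\le i$. The piece on the route of that
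traversal has rank $j$, which is less than the rank of $z$. So $z$ is an internal vertex of the approach.

Otherwise $z$ is the root, or is visited by an ordinary step, or is visited by a traversal of index
greater than $i$. In the last case that traversal ends at $z$, because $\sig(z)\le i$.
In all three cases the algorithm next starts a traversal whose approach begins at $z$.
\end{proof}

\subsection*{Correctness}
Let $X$ consist of the spent vertices, the vertices deleted by $U$, and the endpoints of the edges
deleted by $U$. By Lemma~\ref{lem:count},
\[
|X|\le 2\lambda\,q\,(4\lambda^2)^{L+1}+2k\le f .
\]

Consider an edge $(a,b)$ of $G+U$ that is not in $H+U$. It is an edge of $G$ that is not in $H$.
Let $i$ be the number given for it by Definition~\ref{def:cert}, and let $P$ be the path given by P2
for the set $X$. As $(a,b)$ is not in $H$, the path $P$ has at least two edges. So each edge of $P$
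has an endpoint outside $X$, and no edge or vertex of $P$ is deleted by $U$. Hence $P$ is a path of
$H+U$. In particular, $G+U$ and $H+U$ have the same components.

Now suppose that $(a,b)$ lies in the component of $r$, and let $z$ be the vertex of $P$ that is
visited first. Assume that $z$ is internal. Immediately after its visit, both $a$ and $b$ are near
$z$ along $P$. By P1 we then have $\sig(z)\le i$, while the rank of $z$ is greater than $i$.
By Lemma~\ref{lem:spent} we get $z\in X$, contradicting the choice of $P$.

So $z$ is $a$ or $b$, and the rest of $P$ is unvisited when $z$ is visited. By Lemma~\ref{lem:white},
$(a,b)$ is a back edge. The edges of $H+U$ in the component of $r$ are back edges as well, since the
algorithm is a DFS of $H+U$.

Each signal and each approach is found by one breadth first search. This proves the following theorem.

\begin{theorem}\label{thm:traverse}
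Given a certificate for $G$ with subgraph $H$, a $k$-update $U$ and a root $r$, we can compute a DFS
tree of the component of $r$ in $G+U$ that is rooted at $r$ and contained in $H+U$. The computation is
deterministic, takes polynomial time, and uses space linear in the total size of $H$ and $U$.
\end{theorem}

\begin{remark}
To get a DFS forest of a disconnected graph, let $U$ also insert a new vertex adjacent to all the
others, and take it as the root.
\end{remark}

\section{Building a Certificate in a Single Pass}\label{sec:build}
The streaming algorithm has two parts. The first forms the lanes and {\em releases} the edges incident
to them. The second decides which of the released edges to keep. The pseudo code is in
Appendix~\ref{app:code}.

\subsection{Forming the lanes}\label{sec:lanes}
A vertex is {\em free} if it is not yet on a lane. We keep a buffer $\Buf$ of edges with two free
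endpoints. An arriving edge is added to $\Buf$ if both its endpoints are free. Otherwise it is
released at once.

Whenever $\Buf$ has $sn$ edges, we form a new lane. Repeatedly discarding vertices of degree less than
$s$ from a copy of $\Buf$ leaves a nonempty subgraph of minimum degree at least $s$. In it we greedily
find a path with $s$ vertices, breaking all ties by vertex names. This path is the new lane, and we
store it. It receives an independent random rank in $\{0,\dots,L+1\}$ with
\[
\Pr[\rk\ge i]=p^{\,i}\qquad(0\le i\le L+1).
\]
We then remove from $\Buf$ all the edges incident to the lane, and release them one by one in a fixed order.

At most $n/s\le s$ lanes are formed. Every released edge has an endpoint on a lane at the time of its
release. Note that the lanes, the times at which they are formed, and the sequence of released edges
depend only on the stream. None of them depends on any random choice.

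\subsection{Testing a released edge}\label{sec:test}
For each {\em level} $i\in\{0,\dots,L\}$ we keep a graph $H_i$ on $V$, which is initially empty and
never loses an edge. At any moment, the {\em weight} of a vertex $v$ at level $i$ is
\[
\pi_i(v)=
\begin{cases}
1/F & \text{if $v$ is on a lane of rank at least $i$,}\\
0 & \text{if $v$ is on a lane of rank less than $i$,}\\
p^{\,i}/F & \text{if $v$ is free.}
\end{cases}
\]

A released edge $e=(a,b)$ is {\em offered} to every level $i$ at which both $a$ and $b$ have positive
weight. The level performs $\tau$ independent {\em trials}. A trial draws a set $Y$ that contains each
vertex $v$ independently with probability $\pi_i(v)$. We say that a set of vertices {\em spans} $e$
if $H_i$, as it is just before $e$ is offered, has a short path from $a$ to $b$ with all its internal
vertices in that set. The trial succeeds if $Y$ spans $e$. If fewer than $\tau/2$ trials succeed, the
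level {\em keeps} $e$ by adding it to $H_i$. Otherwise the level {\em rejects} $e$.

At the end of the stream, $H$ is the union of $\Buf$, the lanes and $H_0,\dots,H_L$.

\subsection{What a level knows}\label{sec:know}
Fix the stream and a level $i$. We partition $V$ into {\em blocks}. Each lane that is ever formed is a
block, and each vertex that stays free until the end is a block by itself. This partition is not
random, and every block has at most $s$ vertices. For the analysis in this section only, each single
vertex block also receives an independent rank, with the same distribution as a lane.

For a released edge $e$, the {\em history} $\Hist_e$ records two things:
\begin{enumerate}
\item for each lane formed before $e$ is released, whether its rank is at least $i$, and
\item the sets drawn in the earlier trials of level $i$.
\end{enumerate}
The history determines the current weights at level $i$, the current graph $H_i$, and whether $e$ is
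offered to level $i$. All the vertices of a block $C$ have the same current weight, which we denote
by $\pi_C$.

\begin{lemma}\label{lem:know}
Conditioned on $\Hist_e$, the ranks of the blocks are independent, and every block $C$ satisfies
\[
\Pr[\rk(C)\ge i\mid\Hist_e]=F\pi_C
\qquad\text{and}\qquad
\Pr[\rk(C)>i\mid\Hist_e]=pF\pi_C .
\]
\end{lemma}
\begin{proof}
The trials of level $i$ depend on the ranks only through the first part of the history. So we need
only condition on that part, which consists of one event for each lane formed so far.
This preserves independence. A lane known to have rank at least $i$ has $F\pi_C=1$, and its rank
exceeds $i$ with probability $p$. A lane known to have smaller rank has $\pi_C=0$. For any other
block nothing has been revealed, and $F\pi_C=p^{\,i}$.
\end{proof}

If $e$ is offered to level $i$, let $\sigma_e$ be the probability, given $\Hist_e$, that one trial
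succeeds. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeffding}
\begin{aligned}
\Pr[e\text{ is kept}\mid\Hist_e]&\le e^{-\tau/8}\le n^{-7} &&\text{if }\sigma_e>3/4,\\
\Pr[e\text{ is rejected}\mid\Hist_e]&\le e^{-\tau/8}\le n^{-7} &&\text{if }\sigma_e<1/4.
\end{aligned}
\end{equation}

\subsection{Number of kept edges}

\begin{lemma}\label{lem:size}
For every level $i$, the expected number of edges in $H_i$ at the end of the stream is at most $18nF$.
\end{lemma}
\begin{proof}
At most $ns$ edges have both endpoints in the same block. By~\eqref{eq:hoeffding}, the expected number
of kept edges with $\sigma_e>3/4$ is at most $1$. Call every other kept edge {\em regular}.
As $s\le F$, it suffices to show that the expected number of regular edges is at most $16nF$.

We define a random set $W$ using fresh randomness. Each block $C$ of rank at least $i$ independently
contributes one uniformly random vertex with probability $|C|/(2F)$, and otherwise contributes nothing.
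The other blocks contribute nothing. Then
\[
\Ex|W|=\frac{p^{\,i}n}{2F}.
\]

Call a regular edge $e$ a {\em witness} if both its endpoints are in $W$ and $W$ does not span $e$.
The witnesses form no cycle of length at most $\ell$. Indeed, when the last edge of such a cycle was
offered, the other edges formed a short path in $H_i$ with all its vertices in $W$, so $W$ spans that
edge. By Lemma~\ref{lem:girth} there are at most $2|W|$ witnesses, and their expected number is at
most $p^{\,i}n/F$.

Now fix an edge $e=(a,b)$ and condition on $\Hist_e$ and on $e$ being regular. Given $\Hist_e$, the
trials for $e$ are independent of $W$. So by Lemma~\ref{lem:know}, the blocks contribute to $W$
independently, and $C$ contributes a uniformly random vertex with probability $|C|\pi_C/2$.
The vertices $a$ and $b$ are in different blocks. One of them has weight $1/F$, and the other has
weight at least $p^{\,i}/F$. Hence both are in $W$ with probability at least $p^{\,i}/(4F^2)$.

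Condition on this event as well. The blocks of $a$ and $b$ then contribute no other vertex.
Compare any other block $C$ with a set $Y$ drawn as in a trial. Since $|C|\pi_C\le1$, the set $Y$ meets
$C$ with probability
\[
1-(1-\pi_C)^{|C|}\ge|C|\pi_C/2 .
\]
So we can generate $W\cap C$ by picking a uniformly random element of $Y\cap C$, if there is one, and
retaining it with a suitable fixed probability. Doing so for all these blocks gives a coupling with
$W\setminus\{a,b\}\subseteq Y$. Thus $W$ spans $e$ with probability at most $\sigma_e\le3/4$.

Altogether, a regular edge is a witness with probability at least $p^{\,i}/(16F^2)$. The expected
number of regular edges is therefore at most
\[
\frac{16F^2}{p^{\,i}}\cdot\frac{p^{\,i}n}{F}=16nF.\qedhere
\]
\end{proof}

\subsection{Protection of rejected edges}
A trial samples single vertices, whereas ranks are given to whole blocks. The next lemma passes from
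the former to the latter. It uses the fact that a trial is too sparse to meet most of the blocks.

\begin{lemma}\label{lem:protect}
Condition on a history $\Hist_e$ for which $e$ is offered to level $i$ and $\sigma_e\ge1/4$.
Let $R$ be the union of the blocks of rank greater than $i$. With probability at least $1-n^{-7}$,
the set $R\setminus X$ spans $e$ for every set $X$ of at most $f$ vertices.
\end{lemma}
\begin{proof}
Let $\gamma=pF/\tau$, so that $\gamma\ge9f\ge s$. Blocks of weight zero meet neither $R$ nor the set
drawn by a trial, and we ignore them. For any other block $C$, let
\[
h_C=1-(1-\pi_C)^{|C|}.
\]
Then $h_C\le s\pi_C\le\gamma\pi_C\le1$. We generate a set $Y$ in two stages.

\begin{enumerate}
\item Choose each block $C$ independently with probability $\gamma\pi_C$. Let $Z$ be the union of the
chosen blocks.
\item For each chosen block $C$ independently, do the following with probability $h_C/(\gamma\pi_C)$.
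Draw a subset of $C$ that contains each vertex independently with probability $\pi_C$, conditioned on
being nonempty, and add it to $Y$.
\end{enumerate}

The set $Y$ is distributed exactly as in a trial, and $Y\subseteq Z$. Given $Z$, a vertex of a chosen
block $C$ belongs to $Y$ with probability
\[
\frac{h_C}{\gamma\pi_C}\cdot\frac{\pi_C}{h_C}=\frac1\gamma .
\]

Call $Z$ {\em good} if $\Pr[Y\text{ spans }e\mid Z]\ge1/8$. As
$1/4\le\sigma_e\le\Pr[Z\text{ is good}]+1/8$, the set $Z$ is good with probability at least $1/8$.
Let $Z$ be good and let $|X|\le f$. Given $Z$, the set $Y$ meets $X$ with probability at most
$f/\gamma\le1/9$. So some outcome of $Y$ spans $e$ and avoids $X$. Hence, for a good $Z$, the set
$Z\setminus X$ spans $e$ for every $X$ of size at most $f$.

Finally, take $\tau$ independent copies of $Z$. Their union contains each block $C$ independently, with
probability at most $\tau\gamma\pi_C=pF\pi_C$. By Lemma~\ref{lem:know}, $R$ contains each block $C$
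independently with probability exactly $pF\pi_C$. So the copies can be coupled with $R$ in such a way
that all of them are contained in $R$. The probability that none of them is good is at most
$(7/8)^\tau\le e^{-\tau/8}\le n^{-7}$.
\end{proof}

We now put these facts together. Consider the following bad events.

\begin{enumerate}
\item Some lane has rank $L+1$. This has probability at most $np^{L+1}\le n^{-4}$.
\item Some level rejects an edge $e$ with $\sigma_e<1/4$, or the conclusion of Lemma~\ref{lem:protect}
fails for some level and some offered edge with $\sigma_e\ge1/4$. By~\eqref{eq:hoeffding} and
Lemma~\ref{lem:protect}, this has probability at most $n^2(L+1)\,n^{-7}\le n^{-4}$.
\end{enumerate}

Assume that neither occurs, and let $e$ be an edge of $G$ that is not in $H$. As $e$ is not in the
final buffer, it was released. Let $i$ be the smallest rank among those endpoints of $e$ that were on
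lanes at that time. Then $i\le L$, and P1 holds. Both endpoints had positive weight at level $i$.
So $e$ was offered to level $i$ and was rejected there. Hence $\sigma_e\ge1/4$, and the conclusion of
Lemma~\ref{lem:protect} holds for $e$. Every vertex of $R$ is either on a lane of rank greater than $i$,
or is free at the end and so has rank $\infty$ in the sense of Definition~\ref{def:cert}.
This gives P2.

The buffer and the lanes have at most $sn+n$ edges. Together with Lemma~\ref{lem:size}, we have proved
the following theorem.

\begin{theorem}\label{thm:build}
For every stream, the algorithm of Sections~\ref{sec:lanes} and~\ref{sec:test} outputs a certificate
for $G$ with probability at least $1-2n^{-4}$. At all times it stores at most
$sn+n+\sum_{i}|E(H_i)|$ edges, and the expected final value of $\sum_i|E(H_i)|$ is at most $18(L+1)nF$.
\end{theorem}

\section{Implementation in the Streaming Environment}\label{sec:impl}

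\subsection{Time and space}
A trial needs one breadth first search and $O(n)$ words of temporary space. All its sampling
probabilities are zero or powers of two. Forming a lane takes polynomial time and $O(sn)$ space.
So the algorithm runs in polynomial time, and its space is linear in $(s+L)n$ plus the number of edges
in $H_0,\dots,H_L$.

To make the space bound hold in the worst case, we run $2\lambda$ independent copies during the same pass.
We abandon a copy as soon as its graphs $H_i$ have more than $36(L+1)nF$ edges in total.
These graphs only grow. So by Markov's inequality and Theorem~\ref{thm:build}, each copy is abandoned
with probability at most $1/2$, and all of them are abandoned with probability at most $n^{-2}$.
The probability that some copy, if run to the end, would fail to output a certificate is at most
$4\lambda n^{-4}$. The summary is the output of any surviving copy.

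The total space is $O(\lambda(L+1)nF)$, which we bound using~\eqref{eq:F}. Whenever the summary is a
certificate, Theorem~\ref{thm:traverse} applies to all $U$ and $r$. This proves our main result.

\begin{ThmMain}
For every $0\le k\le n$ there is a randomized polynomial time algorithm that makes one pass over the
edges of an undirected graph $G$, uses $n(\sqrt n+k)\cdot 2^{O(\sqrt{\log n\log\log n})}$ space, and
produces a summary with the following guarantee. With probability at least $1-1/n$, simultaneously for
all $k$-updates $U$ and all vertices $r$ of $G+U$, a DFS tree of the component of $r$ in $G+U$, rooted
at $r$, can be computed in polynomial time from the summary, $U$ and $r$.
\end{ThmMain}

By Theorem~\ref{thm:traverse}, the final traversal also stays within this space bound, apart from space
linear in the size of $U$.

\subsection{Optimality and limits of the model}\label{sec:lower}
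The following observations are routine consequences of known lower bounds. In the {\em Index} problem,
one player holds $N$ bits and sends a single message to a second player, who must report the bit at a
position known only to himself. Success with probability $2/3$ requires a message of $\Omega(N)$
bits~\cite{KremerNR99}.

\begin{enumerate}
\item \textbf{Deletions after the pass.}\\
Let $1\le k\le n/2$. Encode $k(n-k)$ bits as a bipartite graph between a set $A$ of $k$ vertices and the
remaining vertices. To read the bit of a pair $(a,v)$ with $a\in A$, delete $A\setminus\{a\}$ and ask for
a DFS tree rooted at $a$. The tree contains $v$ exactly when $(a,v)$ is an edge. So any summary needs
$\Omega(kn)$ bits, however it is computed.

\item \textbf{Directed graphs.}\\
Encode $\Omega(n^2)$ bits as arcs from a set $A$ to a disjoint set $B$. End the stream with a single arc
from a separate root to some $a\in A$. A DFS tree of the part reachable from the root reveals the
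out-neighbors of $a$. So one pass needs $\Omega(n^2)$ bits.

\item \textbf{Unlimited deletions in the stream.}\\
The vertices that have a child in a DFS forest form a vertex cover of at most twice the minimum
size~\cite{Savage82}. Finding such a cover in one pass over a stream of insertions and deletions requires
$n^{2-o(1)}$ bits~\cite{DarkK20}. The same bound therefore holds for DFS.
\end{enumerate}

The first observation and Theorem~\ref{thm:main} give the following theorem.

\begin{theorem}[Single Pass Fault Tolerant DFS]
Let $\sqrt n\le k\le n/2$. A summary of an undirected graph from which a DFS tree can be reported after any
$k$ deletions can be built with high probability in one pass and $kn^{1+o(1)}$ space. Any such summary needs
$\Omega(kn)$ bits in the worst case.
\end{theorem}

\section{Applications in other settings}\label{sec:apps}

\subsection{Sparse Subgraphs for DFS}
Present the edges of $G$ in any order. With positive probability, the algorithm of Section~\ref{sec:impl}
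returns a certificate within its space bound. By Theorem~\ref{thm:traverse}, the trees computed from that
certificate use only edges of $H+U$. Hence we have the following theorem.

\begin{theorem}
For every $0\le k\le n$, every undirected graph $G$ on $n$ vertices has a subgraph $H$ with
$n^{1+o(1)}(\sqrt n+k)$ edges with the following property. For every $k$-update $U$ and every vertex $r$
of $G+U$, the graph $H+U$ contains a DFS tree, rooted at $r$, of the component of $r$ in $G+U$.
\end{theorem}

\subsection{Incremental Setting}
The state of the algorithm after any prefix of the stream is what it would output if the stream ended there.
So Theorem~\ref{thm:build} applies to each of the fewer than $n^2$ prefixes. By a union bound, with
probability at least $1-(4\lambda+1)n^{-2}\ge1-1/n$, some copy is never abandoned and every surviving copy
holds a certificate after every insertion. We take $k=0$ and apply Theorem~\ref{thm:traverse} after each
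insertion, which gives the following theorem.

\begin{theorem}
For any sequence of edge insertions that is fixed in advance, we can report a DFS forest of the current
undirected graph after every insertion, using polynomial time per insertion and $n^{3/2+o(1)}$ space in total.
All the reported forests are correct with probability at least $1-1/n$.
\end{theorem}

\section{Conclusion}
A DFS tree of an undirected graph can be computed in a single pass while storing only $n^{3/2+o(1)}$ of
its edges. The space bound is nearly optimal if at least $\sqrt n$ deletions must be tolerated.

The main open question is whether one pass and $\tilde O(n)$ space suffice when there are no deletions.
Our exponent comes from a balance between two costs. Lanes with $s$ vertices need a buffer of $sn$ edges,
while the short paths must survive about $n/s$ traversals. A better bound along these lines would have to
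charge each dropped edge only for the traversals that pass close to it. We also do not know whether a
deterministic single pass algorithm can use truly subquadratic space.

\appendix
\section{Pseudo codes}\label{app:code}

\noindent\textbf{Procedure} \textsc{Insert}$(a,b)$: process the next edge of the stream.
\begin{enumerate}
\item If $a$ or $b$ is on a lane, call \textsc{Release}$(a,b)$ and return.
\item Add $(a,b)$ to $\Buf$. If $|\Buf|<sn$, return.
\item Find a path with $s$ vertices in $\Buf$, store it as a lane, and draw its rank.
\item Remove from $\Buf$ each edge incident to the new lane, and call \textsc{Release} on it.
\end{enumerate}

\noindent\textbf{Procedure} \textsc{Release}$(a,b)$: for each level $i$ with $\pi_i(a)>0$ and $\pi_i(b)>0$,
do the following.
\begin{enumerate}
\item Draw $\tau$ independent sets, each containing every vertex $v$ independently with probability $\pi_i(v)$.
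\item Count the sets $Y$ for which $a$ and $b$ are at distance at most $\ell$ in $H_i[Y\cup\{a,b\}]$.
\item If the count is less than $\tau/2$, add $(a,b)$ to $H_i$.
\end{enumerate}

\noindent\textbf{Procedure} \textsc{Report}$(U,r)$: visit $r$ in $H+U$, and repeat the following with the
current vertex $z$ until the search backtracks from $r$.
\begin{enumerate}
\item Let $j=\sig(z)$.
\item If $j=\infty$, move to an unvisited neighbor of $z$, or backtrack if there is none.
\item Otherwise, take a shortest path through unvisited vertices from $z$ to an unvisited vertex $y$ of rank $j$,
and extend it to the farther end of the piece of $y$. Visit the vertices of this route in order, and stop early
at the first one whose signal is less than $j$.
\end{enumerate}

\end{document}
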